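\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\WW}{\mathbb W}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ii}{\mathrm i}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\Var}{Var}

\title{Weakly asymmetric exclusion on a ring:\\
cutoff and its disappearance at the KPZ scale}
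\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the exclusion process with $k\le N/2$ particles on a ring of $N$
sites, with jump rates $1+b$ to the right and $1-b$ to the left. As
$k\to\infty$, it is known to have cutoff for $b=0$ and to have none for $b=1$.
We determine where cutoff is lost. If $b^2k\to0$, there is cutoff at time
$\frac{N^2}{8\pi^2}\log\min\{k,(b^2k)^{-1}\}$, with a window of order $N^2$ and
an explicit Gaussian profile. If $b^2k$ stays bounded away from zero and
infinity, which is the scaling of the KPZ equation, the mixing time is of order
$N^2$ and there is no cutoff. The density $k/N$ is arbitrary and may vanish.

The proof uses geometrically weighted sums over particles, in which the
interaction cancels, and a mollified Hopf--Cole field. Both are adapted from
work of Banerjee, Budhiraja and Rudzis on Brownian particles with asymmetric
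collisions. A Nash-type inequality for relative entropy then turns information
on the height function into convergence in total variation.
\end{abstract}

\section{Introduction}

A sequence of Markov chains has \emph{cutoff} if its distance from equilibrium
falls from nearly one to nearly zero in a window much shorter than the mixing
time. The exclusion process with $k\le N/2$ particles on a ring of $N$ sites
shows how sensitive this property is to a drift. The symmetric process has cutoff
at time $\frac{N^2}{8\pi^2}\log k$ \cite{Lac16,Lac17}. The totally asymmetric
process, which belongs to the Kardar--Parisi--Zhang (KPZ) class, mixes in time of
order $N^2/\sqrt k$ and has no cutoff \cite{SS}. The two processes have the same
invariant law. One is led to ask how much drift it takes to destroy cutoff, and
how the mixing time changes before this happens.

This article answers both questions. Let the particles jump to the right at rate
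$1+b$ and to the left at rate $1-b$, where $b$ and $k$ depend on $N$. We show that
if $k\to\infty$ and $b^2k$ is bounded, then
\begin{equation}\label{eq:headline}
 \tmix(\varepsilon)=\frac{N^2}{8\pi^2}\,
 \log\min\Big\{k,\frac1{b^2k}\Big\}+O(N^2),
\end{equation}
and that within this range cutoff holds if and only if $b^2k\to0$. For instance,
at positive density and with $b=N^{-\alpha}$, there is cutoff at time
\[
 \frac{\min\{1,\,2\alpha-1\}}{8\pi^2}\,N^2\log N\qquad\text{for every }\alpha>\tfrac12,
\]
and there is none for $\alpha=\frac12$. Whenever $b^2k\to0$ we also find the whole
limiting profile; see Theorems \ref{thm:cutoff} and \ref{thm:critical}.

Formula \eqref{eq:headline} has a simple explanation. The height function starts
with an oscillation of order at most $k$. In a time of order $N^2$, the nonlinear
transport caused by the drift reduces the oscillation to order $\min\{k,1/b\}$.
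Diffusion then takes over and damps it at rate $4\pi^2/N^2$, until it reaches the
equilibrium size $\sqrt k$. Cutoff comes from the second stage, and that stage is
absent when $1/b$ is of order $\sqrt k$.

\subsection{Background and related results}

For the symmetric process on the ring, Lacoin proved cutoff with a diffusive window
\cite{Lac17} and identified the profile \cite{Lac16}. Chen \cite{Che} has recently
studied profiles for the symmetric process on discrete tori. For the totally
asymmetric process, Schmid and Sly \cite{SS} rely on periodic last-passage
percolation, which is not available when particles jump both ways. At fixed partial
asymmetry, Aggarwal, Corwin and Schmid \cite{ACS} obtained the scaling limit of the
height function on the ring.

For weak asymmetry on the ring, the logarithmic Sobolev inequality of \cite{Yau,LY}
gives $\tmix=O(N^2\log N)$. This bound does not depend on $b$, and
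\eqref{eq:headline} shows that it can have the wrong order. Bethe ansatz
calculations place the crossover of the spectral gap at $b\asymp N^{-1/2}$ for
positive density \cite{Kim}, but the gap does not determine the mixing time. We
know of no earlier result that locates cutoff when the drift is strong enough to
affect it.

More is known on a segment. With closed ends the process is reversible. Levin and
Peres \cite{LP} found the order of its mixing time for small bias, and Labb\'e and
Lacoin proved cutoff for both fixed and vanishing bias \cite{LL19,LL20}. Thus the
transition found here does not occur there. For a segment with reservoirs at the
triple point, Ferrari and Schmid \cite{FS} obtained the order $N^{3/2+\alpha}$ for
bias $N^{-\alpha}$ with $\alpha<\frac12$, and the same order up to logarithmic
factors for $\alpha=\frac12$.

The linear equation for the exponentiated height of the exclusion process is due to
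G\"artner \cite{Gar}. It underlies the derivation of the KPZ equation by Bertini and
Giacomin \cite{BG}. On a closed segment it yields eigenfunctions, to which Wilson's
method \cite{Wil} applies. On the ring the height is not a function of the
configuration, so these eigenfunctions are lost. We instead estimate the
exponentiated height as a random field.

The way we do so comes from Banerjee, Budhiraja and Rudzis \cite{BBR}, who derive the
KPZ equation from Brownian particles with asymmetric collisions. They write a
mollified Hopf--Cole field as a geometrically weighted sum over particles, so that
the collision terms cancel. They close the moment estimates by summing the quadratic
variation by parts, and they remove the mollification using the monotonicity of the
counting function. These steps do not require the particles to fill a positive
fraction of a lattice, which is why they give us bounds uniform in $k/N$. Mixing times
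are not considered in \cite{BBR}.

\subsection{Main steps of the proof}

In Section \ref{sec:HC} we estimate the Hopf--Cole field from an arbitrary initial
configuration. In Section \ref{sec:osc} we deduce that the height has oscillation
$O(\sqrt k)$ shortly before the time \eqref{eq:headline}. Comparison with a stationary
copy, as in \cite{Lac17}, preserves this bound at later times.

Section \ref{sec:ent} passes from heights to total variation. We show that an
oscillation of order $\sqrt k$ forces the relative entropy to be bounded after any
positive diffusive time. We also show that, for laws with bounded Dirichlet form, the
weak limit of the height determines the distance from equilibrium. Both arguments
use two staggered partitions of the ring. They are related to the two-scale method of
\cite{GOVW} and to the quasi-factorization of entropy in \cite{Ces}. In Section
\ref{sec:limit} we identify the weak limit as a Brownian bridge shifted by a
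sinusoid, and prove the theorems.

\subsection{Notation}

Let $\TT=\ZZ/N\ZZ$. For a function $\varphi$ on $\TT$, put
\[
 \av\varphi=\frac1N\sum_x\varphi(x),\qquad
 \nabla\varphi(x)=N\big(\varphi(x+1)-\varphi(x)\big),\qquad
 \osc\varphi=\max\varphi-\min\varphi .
\]
With $e_m(x)=e^{2\pi\ii mx/N}$ for $-N/2<m\le N/2$, let
$\hat\varphi(m)=\av{\varphi e_m}$ and
\[
 \|\varphi\|_*^2=\sum_{m\ne0}|m|^{1/2}|\hat\varphi(m)|^2 .
\]
The total variation distance is $\|\mu-\mu'\|=\sup_A|\mu(A)-\mu'(A)|$, and
$\erf(x)=\frac2{\sqrt\pi}\int_0^xe^{-u^2}du$. Positive constants $c,C$ may change from
line to line. They never depend on $N$ or on the initial configuration. Estimates are
asserted for all sufficiently large $N$.

\section{Model and Main Results}

Let $1\le k\le N/2$ and $0<b<1$, and set
\[
 \rho=k/N,\qquad p=1+b,\qquad q=1-b,\qquad a=\log(p/q),\qquad \gamma=a\sqrt k .
\]
Negative $b$ and $k>N/2$ reduce to this case by reflection and by exchanging particles
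with holes. The state space consists of all $\eta\in\{0,1\}^\TT$ with $k$ particles.
From now on we speed up time by $N^2$, so that the generator is
\[
 LF(\eta)=N^2\sum_{x\in\TT}\big[p\,\eta(x)(1-\eta(x+1))+q\,\eta(x+1)(1-\eta(x))\big]
 \big[F(\eta^{x,x+1})-F(\eta)\big].
\]
Here $\eta^{x,x+1}$ is $\eta$ with the two indicated coordinates exchanged. The uniform
law $\nu$ is invariant. Define
\[
 d_N(t)=\max_\eta\big\|\PP_\eta(\eta_t\in\cdot)-\nu\big\|,\qquad
 \tmix(\varepsilon)=N^2\inf\{t:d_N(t)\le\varepsilon\}.
\]
Thus $\tmix$ is measured in the original time units. Cutoff means that
$\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ for every $\varepsilon\in(0,1)$.

To state the profile, let
$\Phi(u,v)=\big(1+\sin^2(\pi v)/\sinh^2(u/2)\big)^{1/2}$ and
\begin{equation}\label{eq:Lambda}
 r=\frac{\Phi\big(ak(1-\rho),\rho\big)}{\Phi(a\rho,1/N)\,\Phi\big(a(1-\rho),1/N\big)},
 \qquad \Lambda=\frac{\pi r}{\gamma\sqrt{1-\rho}} .
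\end{equation}
Lemma \ref{lem:initial} will show that $\Lambda\asymp\min\{\sqrt k,1/\gamma\}$.

\begin{theorem}[Cutoff and profile]\label{thm:cutoff}
Suppose that $k\to\infty$ and $b^2k\to0$. Then $\Lambda\to\infty$ and
\[
 \sup_{t\ge0}\Big|d_N(t)-\erf\big(\Lambda e^{-4\pi^2t}\big)\Big|\longrightarrow0 .
\]
In particular, for every $\varepsilon\in(0,1)$,
\[
 \tmix(\varepsilon)=\frac{N^2}{4\pi^2}\Big(\log\Lambda-\log\erf^{-1}(\varepsilon)+o(1)\Big).
\]
\end{theorem}

\begin{theorem}[The KPZ scale]\label{thm:critical}
Suppose that $k\to\infty$ and that $b^2k$ stays in a compact subset of $(0,\infty)$. Then
\begin{enumerate}
\item[(i)] $d_N(t)\le Ce^{-ct}$ for all $t\ge0$;
\item[(ii)] $\limsup_Nd_N(t)<1$ for every $t>0$;
\item[(iii)] $\lim_{t\downarrow0}\liminf_Nd_N(t)=1$.
\end{enumerate}
Consequently $\tmix(\varepsilon)\asymp N^2$ for every $\varepsilon\in(0,1)$, and there is no cutoff.
\end{theorem}

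Passing to subsequences, we obtain the statement made in the introduction.

\begin{corollary}
Suppose that $k\to\infty$ and $\sup_Nb^2k<\infty$. Then \eqref{eq:headline} holds, and
there is cutoff if and only if $b^2k\to0$.
\end{corollary}

\begin{remark}[Special cases]
If $bN\to0$, then $\Lambda\sim N\sin(\pi\rho)/(2\pi\sqrt{k(1-\rho)})$, and we recover the
profile found for $b=0$ in \cite{Lac16}. If $bk\to\infty$ and $b^2k\to0$, then $r\to1$ and
$\Lambda\sim\pi/(2b\sqrt{k(1-\rho)})$.
\end{remark}

\begin{remark}[Scope]
We prove nothing about the strongly driven regime $b^2k\to\infty$. We also do not identify
the limit of $d_N$ in the setting of Theorem \ref{thm:critical}.
\end{remark}

For the rest of the paper we assume that $k\to\infty$ and $\gamma\le\Gamma$ for a fixed
$\Gamma$, on which constants may depend. In particular $a\to0$ and $a\sim2b$.

\section{Estimates for the Hopf--Cole field}\label{sec:HC}

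\subsection{Weighted sums, cancellation of blocked jumps and a martingale representation}

Extend $\eta$ periodically to $\ZZ$. A \emph{counting function} for $\eta$ is a map
$\xi:\ZZ\to\ZZ$ with $\xi(x)-\xi(x-1)=\eta(x)$. We let it evolve with the particles. A jump
from $x$ to $x+1$ lowers $\xi$ by one on $x+N\ZZ$, and the reverse jump raises it by one.
The \emph{height} $h_t(x)=\xi_t(x)-\rho x$ is a function on $\TT$. Its oscillation depends
only on $\eta_t$ and is at most $k$.

Let $z_m=e^{-a\rho+2\pi\ii m/N}$ and $\omega_m=N^2(pz_m+q/z_m-2)$. The Hopf--Cole field is
\[
 Z_t(x)=\frac{\exp\{ah_t(x)-\omega_0t\}}{\av{e^{ah_0}}},\qquad \bar Z_t=\av{Z_t}.
\]
Thus $\bar Z_0=1$, and $Z_{t+\cdot}/\bar Z_t$ is the field of the process restarted from
$\eta_t$. For fixed $N$, all moments of $Z$ are bounded on compact time intervals, since the
number of jumps is dominated by a Poisson variable.

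Let $P_t$ be the semigroup of the random walk on $\TT$ that steps right at rate
$N^2pe^{-a\rho}$ and left at rate $N^2qe^{a\rho}$. Then $P_te_m=e^{(\omega_m-\omega_0)t}e_m$.
The decay rates
\[
 \lambda_m=\operatorname{Re}(\omega_0-\omega_m)
 =N^2(pe^{-a\rho}+qe^{a\rho})\big(1-\cos(2\pi m/N)\big)
\]
satisfy
\begin{equation}\label{eq:lambda}
 \lambda_m=4\pi^2m^2\big(1+O(a^2+m^2/N^2)\big),\qquad \lambda_m\ge cm^2,\qquad
 \lambda_m-\lambda_1\ge cm^2\ \text{ if }|m|\ge2 .
\end{equation}
Finally, define
\[
 R(x)=\frac{Z(x)^2}{a^2\rho}\Big[p(1-e^{-a})^2\eta(x)(1-\eta(x+1))
 +q(e^a-1)^2\eta(x+1)(1-\eta(x))\Big].
\]

\begin{lemma}\label{lem:mart}
For each $\varphi:\TT\to\mathbb C$ and $t>0$, the process $\av{Z_sP_{t-s}\varphi}$,
$0\le s\le t$, is a martingale with predictable quadratic variation
\begin{equation}\label{eq:QV}
 \gamma^2\int_0^s\av{R_u|P_{t-u}\varphi|^2}\,du .
\end{equation}
Moreover,
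\begin{equation}\label{eq:Rmass}
 \av R\le C\av{Z^2},\qquad \av{RZ^2}\le C\av{Z^4},
\end{equation}
and for real $G$ and $F=G^2+G(\cdot-1)^2$,
\begin{equation}\label{eq:Rtest}
 \av{RG^2}\le C\av{Z^2F}+\frac C{ak}\av{|Z^2-1|\,|\nabla F|}.
\end{equation}
\end{lemma}

The next lemma identifies the slowest initial configuration.

\begin{lemma}\label{lem:initial}
The maximum of $|\hat Z_0(1)|$ over initial configurations equals $r$. It is attained when
the particles occupy $k$ consecutive sites. We have $r\asymp\min\{1,ak\}$, and $r\to1$ if
$ak\to\infty$. For every configuration and every $m\ne0$, $|\hat Z_0(m)|\le\min\{1,Cr\}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:mart}]
Label the particles by $X_i=\min\{x:\xi(x)\ge i\}$, so that $X_{i+k}=X_i+N$. Consider
\[
 M_m=\sum_{i=1}^ke^{ai}z_m^{X_i}=\sum_{x\in\TT}\eta(x)e^{ah(x)}e_m(x).
\]
The summand is $k$-periodic in $i$, because $e^{ak}z_m^N=1$. If no jumps were blocked, the
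generator applied to $M_m$ would give $\omega_mM_m$. When $X_{i+1}=X_i+1$, two jumps are
blocked. Their combined contribution is $N^2$ times
\[
 pe^{ai}z_m^{X_i}(z_m-1)+qe^{a(i+1)}z_m^{X_i+1}(z_m^{-1}-1)
 =e^{ai}z_m^{X_i}(z_m-1)(p-qe^a)=0 .
\]
Hence $e^{-\omega_mt}M_m(t)$ is a martingale.

Since $h(x)-h(x-1)=\eta(x)-\rho$, for each $j\ge1$ we have
\[
 (1-e^{-ja})\eta(x)Z(x)^j=Z(x)^j-e^{-ja\rho}Z(x-1)^j.
\]
Summing by parts gives, for any $F$,
\begin{equation}\label{eq:SBP}
 (1-e^{-ja})\av{\eta Z^jF}
 =(1-e^{-ja\rho})\av{Z^jF}-\frac{e^{-ja\rho}}N\av{(Z^j-1)\nabla F}.
\end{equation}
With $j=1$ and $F=e_m$ this reads
\begin{equation}\label{eq:modes}
 (1-e^{-a})\av{\eta Ze_m}=(1-z_m)\hat Z(m).
\end{equation}
The martingale property follows for $\varphi=e_m$, and then for all $\varphi$ by linearity.
A jump across the bond $(x,x+1)$ multiplies $Z(x)$ by $e^{\pm a}$ and leaves the other values
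unchanged. This gives \eqref{eq:QV}.

Finally, $R(x)\le C\rho^{-1}\big(\eta(x)Z(x)^2+\eta(x+1)Z(x+1)^2\big)$, and neighbouring
values of $Z$ are comparable. So \eqref{eq:Rmass} follows from \eqref{eq:SBP} with $F=1$ and
$j=2,4$, and \eqref{eq:Rtest} follows from \eqref{eq:SBP} with $j=2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:initial}]
We have $|1-e^{u+2\pi\ii v}|=|1-e^u|\,\Phi(u,v)$. If $X_i=i$ for $1\le i\le k$, then $M_0$ and
$M_1$ are geometric sums, and \eqref{eq:modes} gives
\[
 |\hat Z_0(1)|=\frac{1-z_0}{|1-z_1|}\,\frac{|M_1|}{M_0}=r .
\]

Now take a maximizing configuration, and write $\hat Z_0(1)=r_0e^{\ii\phi}$ with $0<r_0<1$. Put
$w(x)=\cos(2\pi x/N-\phi)-r_0$. Then $\av{e^{ah}w}\le0$ for every configuration, with equality
for the maximizer. Call $x$ a peak if $(\eta(x),\eta(x+1))=(1,0)$, and a valley if this pair is
$(0,1)$. The height can be lowered at a peak and raised at a valley. So for the maximizer,
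$w\ge0$ at peaks and $w\le0$ at valleys. On the circle, $\{w\ge0\}$ is a closed arc, and $w>0$ in
its interior. Two distinct peaks would enclose a valley in that interior. Hence there is only one
peak, the particles are consecutive, and $r_0=r$.

Next, $\Phi(a\rho,1/N)\asymp1+1/(ak)$. The other two factors in \eqref{eq:Lambda} are both of
order $1+1/(aN)$, as one sees by treating $ak\le1$ and $ak>1$ separately. All three tend to one if
$ak\to\infty$. For the last assertion, $|\hat Z_0(m)|\le\bar Z_0=1$. Also
$|\hat Z_0(m)|\le\av{|Z_0-1|}\le e^{ak}-1$ for $m\ne0$, because $\osc h_0\le k$.
\end{proof}

\subsection{Second moment bounds}

\begin{lemma}\label{lem:second}
For every initial configuration and $0<t\le1+\gamma^{-2}$, we have
$\EE\av{Z_t^2}\le C(1+t^{-1/2})$ and
\[
 \Var\hat Z_t(m)\le C\gamma^2(t+\sqrt t)\ \text{ for all }m,\qquad
 \Var\hat Z_t(m)\le \frac{C\gamma^2(1+t^{-1/2})}{m^2}\ \text{ for }m\ne0 .
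\]
\end{lemma}

\begin{proof}
Let $g(t)=\EE\av{Z_t^2}$ and $\Theta(t)=1+t^{-1/2}$. By Lemma \ref{lem:mart},
\begin{equation}\label{eq:meanvar}
 |\EE\hat Z_t(m)|=e^{-\lambda_mt}|\hat Z_0(m)|,\qquad
 \Var\hat Z_t(m)\le C\gamma^2\int_0^te^{-2\lambda_m(t-s)}g(s)\,ds .
\end{equation}
Summing over $m$ with Parseval's identity gives $g\le C\Theta+C\gamma^2\,\Theta*g$, where $*$
denotes convolution on $[0,t]$. In the stated range of times,
$\gamma^2(\Theta*\Theta)(t)\le C\gamma^2(1+t)\le C$. One iteration therefore yields
\[
 g(t)\le C\Theta(t)+C\gamma^2\int_0^tg(s)\,ds .
\]
Gr\"onwall's lemma gives $g\le C\Theta$. Inserting this in \eqref{eq:meanvar} proves the variance
bounds.
\end{proof}

\subsection{Continuity estimates for the mollified field}

To take logarithms we need to control $Z$ at every site. Let $\ell=\lfloor N/\sqrt k\rfloor$, so
that $\sqrt k\le N/\ell\le2\sqrt k$. Define
\[
 \chi_x=\frac N\ell\,\mathbf 1_{\{x+1,\dots,x+\ell\}},\qquad \cZ_t(x)=\av{Z_t\chi_x}.
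\]
This is the analogue of the smoothing scale used for the moment bounds in \cite{BBR}. Since $\xi$ is
nondecreasing and $a\rho\ell\le\gamma$, we have $Z(x)\le e^{2\gamma}Z(x')$ whenever
$0\le x'-x\le2\ell$. Hence
\begin{equation}\label{eq:sandwich}
 e^{-2\gamma}\cZ_t\big((j-1)\ell\big)\le Z_t(x)\le e^{2\gamma}\cZ_t\big((j+1)\ell\big)
 \qquad\text{for }j\ell\le x\le(j+1)\ell .
\end{equation}
Let $U_t$ be the piecewise linear function with $U_t(j\ell/N)=\gamma^{-1}(\cZ_t(j\ell)-1)$ for
$j\in\ZZ$.

\begin{lemma}\label{lem:moll}
Fix $B<\infty$ and $t\in(0,1]$. As $N$ and the initial configuration vary subject to
$\|Z_0\|_*\le B\gamma$, the quantity $\sup_u\EE\,U_t(u)^4$ stays bounded, and the laws of $U_t$ are
tight in $C([-1,2])$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $B$. Put
\[
 y(s)=1+\gamma^{-4}\max_x\EE|Z_s(x)-1|^4 .
\]
Then $\EE Z_s(x)^4\le Cy(s)$ and $\|Z_s(x)^2-1\|_{L^2(\PP)}\le C\gamma\,y(s)^{1/2}$. In
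\eqref{eq:Rtest} we have $\av{|\nabla F|}\le4\av{G^2}^{1/2}\av{(\nabla G)^2}^{1/2}$. Since
$\gamma/(ak)=k^{-1/2}$, Minkowski's inequality gives
\begin{equation}\label{eq:RG}
 \big\|\av{R_sG^2}\big\|_{L^2(\PP)}\le Cy(s)^{1/2}\sum_m\Big(1+\frac{m^2}k\Big)|\hat G(m)|^2 .
\end{equation}

Let $\varphi$ be real with $|\varphi|\le4\sqrt k$, and consider the martingale of Lemma
\ref{lem:mart}. The square of its jump at site $x$ is at most $C\gamma^2Z(x)^2/N^2$. By
\eqref{eq:Rmass}, the expected sum of the fourth powers of its jumps is at most
$C\gamma^4kN^{-2}\int_0^ty$, and $kN^{-2}\le1/k$. The Burkholder--Rosenthal inequality and
\eqref{eq:RG} now give, for any $t\le1$,
\begin{multline}\label{eq:fourth}
 \gamma^{-4}\,\EE\big|\av{Z_t\varphi}-\av{Z_0P_t\varphi}\big|^4\\
 \le C\bigg(\int_0^ty(s)^{1/2}\sum_m\Big(1+\frac{m^2}k\Big)|\hat\varphi(m)|^2
 e^{-2\lambda_m(t-s)}\,ds\bigg)^2+\frac Ck\int_0^ty(s)\,ds .
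\end{multline}

First take $\varphi=\chi_x$. Then $|\hat\varphi(m)|\le\min\{1,\sqrt k/|m|\}$, so the sum in
\eqref{eq:fourth} is at most $C(t-s)^{-1/2}$. By the Cauchy--Schwarz inequality,
\[
 |\av{Z_0P_t\chi_x}-1|\le\sum_{m\ne0}e^{-\lambda_mt}|\hat Z_0(m)|\le Ct^{-1/8}\|Z_0\|_* .
\]
By \eqref{eq:sandwich}, $|Z_t(x)-1|$ is at most $C\gamma$ plus a constant times the sum of two values
of $|\cZ_t-1|$. Combining these estimates, and applying the Cauchy--Schwarz inequality to the time
integral, we obtain
\[
 y(t)\le Ct^{-1/2}+C\int_0^t(t-s)^{-1/2}y(s)\,ds,\qquad 0<t\le1 .
\]
Iterating once and using Gr\"onwall's lemma gives $y(t)\le Ct^{-1/2}$. This proves the moment bound.

Now fix $t$, and let constants depend on it. Take $\varphi=\chi_x-\chi_{x'}$, and put
$\delta=|x-x'|/N\le5$. Then
\[
 \Big(1+\frac{m^2}k\Big)|\hat\varphi(m)|^2\le C\min\{1,m^2\delta^2\},\qquad
 \int_0^ts^{-1/4}e^{-2\lambda_m(t-s)}ds\le \frac C{m^2}\quad(m\ne0).
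\]
Hence the right side of \eqref{eq:fourth} is at most $C(\delta^2+1/k)$. Also
$|\av{Z_0P_t\varphi}|\le C\gamma\delta$. For distinct multiples $x,x'$ of $\ell$ we have
$1/k\le4\delta^2$. Therefore
\[
 \EE|U_t(u)-U_t(u')|^4\le C|u-u'|^2
\]
at the grid points, and by interpolation on all of $[-1,2]$. Kolmogorov's criterion gives tightness.
\end{proof}

\section{Oscillation estimates for the height}\label{sec:osc}

We use the standard coupling of counting functions. Each $x\in\TT$ carries two Poisson clocks, of rates
$N^2p$ and $N^2q$. The first lowers $\xi(x)$ when this is allowed, and the second raises it. If
$\xi\le\xi'$, $\xi(x)=\xi'(x)$ and $\xi'(x)$ can be lowered, then so can $\xi(x)$. The corresponding
statement holds for raising. Thus the coupling preserves the pointwise order. It also commutes with the
addition of integers.

When $\gamma\to0$, put $t_*=(4\pi^2)^{-1}\log\Lambda$. Since $\Lambda\asymp\min\{\sqrt k,1/\gamma\}$,
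it follows from \eqref{eq:lambda} that
\begin{equation}\label{eq:tstar}
 t_*\to\infty,\qquad \gamma^2t_*\to0,\qquad(\lambda_1-4\pi^2)t_*\to0,\qquad
 re^{-\lambda_1t_*}\sim\frac{\gamma\sqrt{1-\rho}}\pi .
\end{equation}
By \eqref{eq:lambda}, \eqref{eq:meanvar} and Lemmas \ref{lem:initial} and \ref{lem:second}, we then have,
for fixed $S$ and $|t-t_*|\le S$,
\begin{equation}\label{eq:window}
 \EE\|Z_t\|_*^2\le C_S\gamma^2,\qquad \EE(\bar Z_t-1)^2\le C_S\gamma^2t_*\to0 .
\end{equation}

\begin{proposition}\label{prop:osc}
The following hold uniformly over initial configurations.
\begin{enumerate}
\item[(i)] Suppose that $\gamma\to0$. For all $S,\varepsilon>0$ there is $B$ such that
\[\PP\big(\osc h_{t_*-S}\le B\sqrt k\big)\ge1-\varepsilon.\]
\item[(ii)] Suppose that $\gamma\ge1/\Gamma$. For every $t\in(0,1]$ there are $B,c>0$ such that
\[\PP\big(\osc h_{2t}\le B\sqrt k\big)\ge c.\]
\end{enumerate}
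\end{proposition}

Once the oscillation is of order $\sqrt k$, it stays so.

\begin{lemma}\label{lem:stable}
We have $\nu[(\osc h)^2]\le Ck$. For every initial law and all $t\ge0$,
\[\EE(\osc h_t)^2\le C\big(k+\EE(\osc h_0)^2\big).\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:osc}]
(i) By \eqref{eq:window} there is $B_1$ such that $\|Z\|_*\le B_1\gamma\bar Z$ at time $t_*-S-1$, with
probability at least $1-\varepsilon/2$. On this event, restart the process and apply Lemma \ref{lem:moll}
with $t=1$. By \eqref{eq:sandwich}, there is $B_2$ such that the restarted field satisfies
$\max_x|Z_1(x)-1|\le B_2\gamma$ with probability at least $1-\varepsilon/2$. In that case
\[
 \osc h_{t_*-S}\le\frac1a\log\frac{1+B_2\gamma}{1-B_2\gamma}\le3B_2\sqrt k .
\]

(ii) Constants may now depend on $t$. We have $\EE\bar Z_t=1$. By Lemma \ref{lem:second} and
\eqref{eq:meanvar}, both $\EE\bar Z_t^2$ and $\EE\|Z_t\|_*^2$ are bounded. The Paley--Zygmund and Markov
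inequalities give $B_1$ such that $\|Z_t\|_*\le B_1\gamma\bar Z_t$ with probability at least $c$. Restart
the process on this event. It remains to bound the oscillation after a further time $t$, and Lemma
\ref{lem:moll} is now available.

The walk with semigroup $P_t$ is the sum of a symmetric walk with rates at least $N^2/2$ and an independent
one-sided walk. By the local limit theorem for the symmetric walk, all its transition probabilities at time
$t$ are at least $c_1/N$, for some $c_1>0$. Hence $\EE\cZ_t(x)=\av{Z_0P_t\chi_x}\ge c_1$. By Lemma
\ref{lem:moll} and the Paley--Zygmund inequality, $\PP(\cZ_t(j\ell)\ge c_1/2)\ge c_2>0$ for all $j$. By
tightness we can cover $[-N,2N]$ by a bounded number $n_0$ of intervals $I$ such that
\[
 \PP\Big(\min_{j\ell\in I}\cZ_t(j\ell)\ge c_1/4\Big)\ge c_2/2\qquad\text{for each }I.
\]

These events are increasing in $\xi_t$. Harris's theorem \cite{Har} states that a monotone Markov chain on a
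finite partially ordered set, which jumps only between comparable states, has positively correlated increasing
events at each time if it starts from a deterministic state. We apply it to $\xi$ with jumps out of
$\{|\xi-\xi_0|\le J\}$ suppressed, and let $J\to\infty$. All $n_0$ events therefore occur with probability at
least $c_3=(c_2/2)^{n_0}$.

By tightness again, there is $C$ such that $\max_{j\ell\in[-N,2N]}\cZ_t(j\ell)\le C$ with probability at least
$1-c_3/2$. So by \eqref{eq:sandwich}, with probability at least $c_3/2$ the ratio $\max Z_t/\min Z_t$ is at most
a constant. Then $\osc h_t\le C/a\le C\Gamma\sqrt k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stable}]
Under $\nu$, the sequence $(h(x)-h(0))/(N-x)$, $0\le x<N$, is a martingale, and $\Var(h(x)-h(0))\le k$. Doob's
inequality on half of the ring, together with reflection, gives the first bound.

Couple $h$ with a process $h'$ started from $\nu$. The difference $h-h'$ is integer valued. By the two properties
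of the coupling, its oscillation does not increase. Hence
$\osc h_t\le\osc h_0+\osc h'_0+\osc h'_t$, and the second bound follows from the first.
\end{proof}

\section{Entropy and total variation}\label{sec:ent}

For a probability density $f$ with respect to $\nu$, let
\[
 H(f)=\nu[f\log f],\qquad
 \cD(f)=N^2\sum_{x\in\TT}\nu\Big[\big(\sqrt{f(\eta^{x,x+1})}-\sqrt{f(\eta)}\big)^2\Big].
\]
Since $p+q=2$, the symmetric part of $L$ in $L^2(\nu)$ is the symmetric exclusion generator. Thus the density
$f_t$ of $\eta_t$ satisfies
\begin{equation}\label{eq:diss}
 \frac d{dt}H(f_t)\le2\nu\big[\sqrt{f_t}\,L\sqrt{f_t}\big]=-\cD(f_t).
\end{equation}

We use the logarithmic Sobolev inequality of Yau \cite{Yau}; see also \cite{LY}. There is an absolute constant $C$
with the following property. If $\nu'$ is the uniform law on configurations of a path of $n'$ sites with any given
number of particles, and $f$ is a density with respect to $\nu'$, then
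\begin{equation}\label{eq:LSI}
 \nu'[f\log f]\le C(n')^2\sum_{x=1}^{n'-1}
 \nu'\Big[\big(\sqrt{f(\eta^{x,x+1})}-\sqrt{f(\eta)}\big)^2\Big].
\end{equation}
In particular $H\le C\cD$.

Let $\fh\in C([0,1])$ be the linear interpolation of $\fh(x/N)=k^{-1/2}(h(x)-h(0))$. If $\rho\to\rho_\infty$, then
under $\nu$ the law of $\fh$ converges to the law $\WW$ of $\sqrt{1-\rho_\infty}$ times a standard Brownian bridge
\cite[Theorem 24.1]{Bil}.

The following two propositions are the results of this section.

\begin{proposition}\label{prop:nash}
If $\osc h_0\le B\sqrt k$ almost surely, then
\[H(f_t)\le C(1+B^2)(1+t^{-1})e^{-ct}\qquad\text{for all }t>0.\]
\end{proposition}

\begin{proposition}\label{prop:transfer}
Suppose that $\rho\to\rho_\infty$. Let $f^N$ be densities with $\sup_N\cD(f^N)<\infty$, and suppose that the law of
$\fh$ under $f^N\nu$ converges weakly to $\QQ$. Then $\|f^N\nu-\nu\|\to\|\QQ-\WW\|$.
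\end{proposition}

Both proofs use the same decomposition. Let $n\le N$ be even. For $0\le j\le n$, put $x_j=\lfloor jN/n\rfloor$ and let
$S_j$ be the number of particles in $(0,x_j]$. Define
\[
 Y=(S_j:0<j<n,\ j\text{ even}),\qquad Y'=(S_j:0<j<n,\ j\text{ odd}).
\]
Thus $Y$ records the particle numbers in a partition $\mathcal P$ of the ring into $n/2$ arcs. Likewise $Y'$ records them
in a staggered partition $\mathcal P'$ into $n/2+1$ arcs. All these arcs have length between $N/(2n)$ and $4N/n$.

Write $H_Y(f)$ for the relative entropy of the law of $Y$ under $f\nu$ with respect to its law under $\nu$. Given $Y$, the
measure $\nu$ is a product of uniform measures on the arcs of $\mathcal P$, and similarly for $Y'$. So \eqref{eq:LSI} and
tensorization give
\begin{equation}\label{eq:twoscale}
 H(f)-H_Y(f)\le Cn^{-2}\cD(f),\qquad H(f)-H_{Y'}(f)\le Cn^{-2}\cD(f).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:nash}]
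Let $f$ be any density, and put $\mu=f\nu$ and $V=1+k^{-1}\mu[(\osc h)^2]$. We first prove the Nash-type inequality
\begin{equation}\label{eq:nash}
 H(f)\le C_0\Big(V+\sqrt{V\cD(f)}\Big).
\end{equation}
Let
\[
 \kappa(y,y')=\frac{\nu(Y=y,\,Y'=y')}{\nu(Y=y)\,\nu(Y'=y')}.
\]
The mutual information of $Y$ and $Y'$ under $\mu$ is nonnegative. Therefore
\[
 H(f)\ge H_{(Y,Y')}(f)\ge H_Y(f)+H_{Y'}(f)-\mu[\log\kappa(Y,Y')].
\]
Together with \eqref{eq:twoscale} this gives
\begin{equation}\label{eq:shearer}
 H(f)\le Cn^{-2}\cD(f)+\mu[\log\kappa(Y,Y')].
\end{equation}

For an arc $I$ containing $v$ particles, let $\beta(I)$ be the probability that a binomial variable with parameters $|I|$ and
$\rho$ equals $v$. Since $\nu$ is a conditioned Bernoulli measure,
\begin{equation}\label{eq:kappa}
 \kappa(Y,Y')=\frac{\beta(\TT)\prod_{j=1}^n\beta\big((x_{j-1},x_j]\big)}
 {\prod_{I\in\mathcal P}\beta(I)\prod_{I\in\mathcal P'}\beta(I)} .
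\end{equation}
With $\bar v=\rho|I|$, and because $\rho\le\frac12$,
\[
 \frac c{\sqrt{1+\bar v}}\exp\Big\{-C\frac{(v-\bar v)^2}{\bar v}\Big\}\le\beta(I)\le\frac C{\sqrt{1+\bar v}} .
\]
The upper bound is the usual bound on the largest binomial probability. For the lower bound, Stirling's formula gives
$\beta(I)\ge c(1+v)^{-1/2}e^{-|I|D}$, where $D$ is the relative entropy of Bernoulli$(v/|I|)$ with respect to Bernoulli$(\rho)$.
One then uses
\[
 |I|D\le\frac{2(v-\bar v)^2}{\bar v},\qquad
 \frac{1+v}{1+\bar v}\le\exp\Big\{1+\frac{(v-\bar v)^2}{\bar v}\Big\}.
\]

The numerator and denominator of \eqref{eq:kappa} each have $n+1$ factors. So the powers of $1+k/n$ cancel. In the denominator
$\bar v\asymp k/n$ and $|v-\bar v|\le\osc h$. It follows that
\[\log\kappa\le Cn+Cn^2(\osc h)^2/k,\]
and \eqref{eq:shearer} becomes $H(f)\le C(n^{-2}\cD(f)+n^2V)$. Choose an even $n$ comparable to $1+(\cD(f)/V)^{1/4}$. This is
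possible with $n\le N$, since $\cD(f)\le2N^3$. We obtain \eqref{eq:nash}.

By Lemma \ref{lem:stable}, along the evolution $V\le V_0:=C(1+B^2)$ at all times. While $H(f_t)\ge2C_0V_0$, the bounds
\eqref{eq:diss} and \eqref{eq:nash} give
\[
 \frac d{dt}H(f_t)\le-\frac{H(f_t)^2}{4C_0^2V_0}.
\]
Hence $H(f_t)\le CV_0(1+t^{-1})$, whatever the initial entropy. For $t\ge1$, exponential decay follows from \eqref{eq:diss} and
$H\le C\cD$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Total variation distance decreases under measurable maps and is lower semicontinuous under weak convergence. This gives the lower
bound.

For the upper bound, fix an even $n\ge4$. Let $\Pi$ and $\Pi'$ be the conditional expectations under $\nu$ given $Y$ and $Y'$. By
\eqref{eq:twoscale} and Pinsker's inequality, $f^N$ is within $C/n$ of both $\Pi f^N$ and $\Pi'f^N$ in $L^1(\nu)$. It is therefore
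within $2C/n$ of $\Pi'\Pi f^N$. Consequently
\begin{equation}\label{eq:kernel}
 \|f^N\nu-\nu\|\le C/n+\|\alpha_NK_N-\alpha_N^0K_N\| .
\end{equation}
Here $\alpha_N$ and $\alpha_N^0$ are the laws of $Y$ under $f^N\nu$ and $\nu$, and $K_N(y,\cdot)=\nu(Y'\in\cdot\mid Y=y)$.

Replace each $S_j$ by $k^{-1/2}(S_j-\rho x_j)=\fh(x_j/N)$, and spread each atom of $Y'$ uniformly over its lattice cell. This does
not change the last term of \eqref{eq:kernel}. Now $\alpha_N$ and $\alpha_N^0$ converge weakly to the corresponding marginals
$\alpha$ and $\alpha^0$ of $\QQ$ and $\WW$.

Given $Y$, the coordinates of $Y'$ are independent under $\nu$, and each is a rescaled hypergeometric variable. A hypergeometric
probability is a product of two binomial probabilities divided by a third. By the de Moivre--Laplace local limit theorem and
Scheff\'e's lemma, $K_N(y_N,\cdot)\to K(y,\cdot)$ in total variation whenever $y_N\to y$. Under $K(y,\cdot)$ the coordinates are
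independent Gaussians, with means $(y_{j-1}+y_{j+1})/2$ and variance $(1-\rho_\infty)/(2n)$, where $y_0=y_n=0$.

By Skorokhod's representation and bounded convergence, $\alpha_NK_N\to\alpha K$ and $\alpha_N^0K_N\to\alpha^0K$ in total variation.
The last term of \eqref{eq:kernel} thus tends to $\|\alpha K-\alpha^0K\|\le\|\QQ-\WW\|$. Let $n\to\infty$.
\end{proof}

\section{Identification of the limit and proofs of the theorems}\label{sec:limit}

\subsection{The Gaussian limit in the cutoff window}

In this subsection $\gamma\to0$, and the initial configurations are deterministic and arbitrary. Fix $S,\varepsilon>0$. By
Proposition \ref{prop:osc}(i), for some $B$ the event $\{\osc h_{t_*-S-1}\le B\sqrt k\}$ has probability at least $1-\varepsilon$.
Let $g_t$ be the density of $\eta_t$ conditioned on this event. The Markov property, Proposition \ref{prop:nash} and
\eqref{eq:diss} give, for $t\ge t_*-S$,
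\begin{equation}\label{eq:regular}
 \|f_t\nu-g_t\nu\|\le\varepsilon,\qquad H(g_t)\le C_{S,\varepsilon},\qquad
 \int_{t_*-S}^\infty\cD(g_u)\,du\le C_{S,\varepsilon}.
\end{equation}
By the entropy inequality, for any set $A$ of configurations and $t\ge t_*-S$,
\begin{equation}\label{eq:contig}
 \PP(\eta_t\in A)\le\varepsilon+\frac{C_{S,\varepsilon}+\log2}{\log(1/\nu(A))}.
\end{equation}
Since $\varepsilon$ is arbitrary, tightness and convergence in probability under $\nu$ carry over to the process at these times.

\begin{lemma}\label{lem:gauss}
Let $t=t_N$ with $t-t_*$ bounded. Suppose that $\rho\to\rho_\infty$ and $\gamma^{-1}\EE\hat Z_t(1)\to\zeta\in\mathbb C$. Put
$\psi(u)=2\operatorname{Re}(\zeta e^{-2\pi\ii u})$. Then the law of $\fh_t$ converges to the translate $\WW_\zeta$ of $\WW$ by
$\psi-\psi(0)$. Moreover,
\begin{equation}\label{eq:CM}
 \|\WW_\zeta-\WW\|=\erf\Big(\frac{\pi|\zeta|}{\sqrt{1-\rho_\infty}}\Big).
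\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:contig}, the laws of $\fh_u$ are tight for $u-t_*$ bounded. In particular $a\osc h_u=O(\gamma)$ in probability. Together
with \eqref{eq:window}, this shows that, in probability and uniformly in $x$,
\begin{equation}\label{eq:linearize}
 Z_u(x)=\bar Z_u\big(1+a(h_u(x)-\av{h_u})+O(\gamma^2)\big),\qquad \bar Z_u\to1 .
\end{equation}

Let $\varphi(u)=\sum_{m\ne0}c_me^{2\pi\ii mu}$ be a real trigonometric polynomial. We also write $\varphi$ for the function
$x\mapsto\varphi(x/N)$ on $\TT$. By \eqref{eq:linearize} and tightness,
\[
 \gamma^{-1}\av{Z_t\varphi}-\int_0^1\fh_t\varphi\longrightarrow0\quad\text{in probability}.
\]
The laws of these linear functionals determine a law on continuous functions vanishing at $0$. It therefore suffices to show that
$\gamma^{-1}\av{Z_t\varphi}$ is asymptotically Gaussian, with mean $\int\psi\varphi$ and with the variance of $\int\fh\varphi$
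under $\WW$, which is
\begin{equation}\label{eq:variance}
 (1-\rho_\infty)\sum_{m\ne0}\frac{|c_m|^2}{4\pi^2m^2}.
\end{equation}

For $|m|\ge2$, Lemma \ref{lem:initial}, \eqref{eq:meanvar} and \eqref{eq:tstar} give
$\gamma^{-1}|\EE\hat Z_t(m)|\le Ce^{-(\lambda_m-\lambda_1)t}\to0$. So the mean converges as required.

Now consider the martingale $u\mapsto\gamma^{-1}\av{Z_uP_{t-u}\varphi}$, and fix $S$. By \eqref{eq:QV}, \eqref{eq:Rmass} and Lemma
\ref{lem:second}, its increment over $[0,t-S]$ has variance at most $Ce^{-cS}$. For the remaining interval, we claim that for each
$s\in[0,S]$,
\begin{equation}\label{eq:bracket}
 \av{R_{t-s}(P_s\varphi)^2}\longrightarrow
 2(1-\rho_\infty)\sum_m|c_m|^2e^{-8\pi^2m^2s}\qquad\text{in }L^1(\PP).
\end{equation}

To see this, let $\sigma(x)=\mathbf 1\{\eta(x)\ne\eta(x+1)\}$. By \eqref{eq:linearize}, $R=(1+o(1))\rho^{-1}\sigma$ at time $t-s$, in
probability and uniformly in $x$. Under $\nu$, the variable $\sigma(x)$ has mean $2\rho(1-\rho)N/(N-1)$. The covariance of its values at
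two disjoint bonds is $O(\rho^2/k)$. So for deterministic, uniformly bounded $F$,
\[
 \nu\Big[\big(\rho^{-1}\av{\sigma F}-2(1-\rho)\av F\big)^2\Big]\le C/k .
\]
Taking $F=(P_s\varphi)^2$ and using \eqref{eq:contig}, we obtain \eqref{eq:bracket} in probability. By \eqref{eq:Rmass}, the left side of
\eqref{eq:bracket} is at most $C+C\av{(Z_{t-s}-1)^2}$. By \eqref{eq:window} the last term tends to zero in $L^1(\PP)$, uniformly in
$s\le S$. This proves the claim, and allows us to integrate it in $s$.

Since $Z_u(x)\le N\bar Z_u$, each jump of the martingale is at most $Ck^{-1/2}\sup_{u\le t}\bar Z_u$ in absolute value. This tends to zero
in $L^2(\PP)$, by Doob's inequality. We now use the martingale central limit theorem \cite[Theorem 7.1.4]{EK}. It gives a Gaussian limit when
the predictable quadratic variations are continuous and converge in probability to a deterministic continuous function, and the largest jump
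tends to zero in $L^2$. The increment over $[t-S,t]$ is therefore asymptotically centred Gaussian, with variance the integral over $[0,S]$ of
the right side of \eqref{eq:bracket}. Letting $S\to\infty$ gives \eqref{eq:variance}.

Finally, the squared Cameron--Martin norm of $\psi-\psi(0)$ is
\[
 \frac1{1-\rho_\infty}\int_0^1(\psi')^2=\frac{8\pi^2|\zeta|^2}{1-\rho_\infty}.
\]
A translation of norm $v$ moves a Gaussian measure by $\erf(v/(2\sqrt2))$ in total variation. This is \eqref{eq:CM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
Fix $s\in\mathbb R$ and a sequence of initial configurations. By Lemma \ref{lem:initial}, we may pass to a subsequence along which
$\rho\to\rho_\infty$ and $|\hat Z_0(1)|/r\to\vartheta\in[0,1]$. We show that
\begin{equation}\label{eq:pointwise}
 \|f_{t_*+s}\nu-\nu\|\longrightarrow\erf\big(\vartheta e^{-4\pi^2s}\big).
\end{equation}
In doing so we may pass to further subsequences.

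Suppose that $t_N-t_*\to s'$. By \eqref{eq:meanvar} and \eqref{eq:tstar}, every limit point $\zeta$ of $\gamma^{-1}\EE\hat Z_{t_N}(1)$ satisfies
\[
 \frac{\pi|\zeta|}{\sqrt{1-\rho_\infty}}=\vartheta e^{-4\pi^2s'}.
\]
Taking $t_N=t_*+s$, the lower bound in \eqref{eq:pointwise} follows from Lemma \ref{lem:gauss} and lower semicontinuity.

For the upper bound, fix $\varepsilon\in(0,1)$ and use \eqref{eq:regular} with $S=|s|+1$. There are times
$t_N\in[t_*+s-\varepsilon,\,t_*+s]$ at which $\cD(g_{t_N})$ is bounded in $N$. By Lemma \ref{lem:gauss}, along a subsequence the law of $\fh$ under
$f_{t_N}\nu$ converges to some $\WW_\zeta$. Since $g_{t_N}\le f_{t_N}/(1-\varepsilon)$, its law under $g_{t_N}\nu$ is tight, and we may assume that it
converges to some $\QQ$. Then $\|\QQ-\WW_\zeta\|\le\varepsilon$. The distance from equilibrium is nonincreasing in time, so Proposition
\ref{prop:transfer} gives
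\[
 \limsup_N\|f_{t_*+s}\nu-\nu\|\le\varepsilon+\|\QQ-\WW\|
 \le2\varepsilon+\erf\big(\vartheta e^{-4\pi^2(s-\varepsilon)}\big).
\]
Letting $\varepsilon\to0$ proves \eqref{eq:pointwise}.

Consecutive particles give $\vartheta=1$. Hence $d_N(t_*+s)\to\erf(e^{-4\pi^2s})$ for every $s$. The functions $d_N$ are monotone, and the limit
decreases continuously from one to zero. The convergence is therefore uniform.
\end{proof}

\subsection{Absence of cutoff at the KPZ scale}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Choose $\Gamma$ so that $1/\Gamma\le\gamma\le\Gamma$.

(i) Take $B$ from Proposition \ref{prop:osc}(ii) with $t=1$. Let $\tau$ be the first time in $\{2,4,\dots\}$ at which $\osc h\le B\sqrt k$. By the Markov
property, $\PP(\tau>t/2)\le Ce^{-ct}$. On $\{\tau\le t/2\}$, apply Proposition \ref{prop:nash} to the process restarted at $\tau$, and then use Pinsker's
inequality.

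(ii) Fix $t\in(0,1]$. By Proposition \ref{prop:osc}(ii), the event $\{\osc h_{2t}\le B\sqrt k\}$ has probability at least $c_t>0$. By Proposition
\ref{prop:nash}, the law of $\eta_{3t}$ conditioned on this event has relative entropy at most a constant $C_t$. The Bretagnolle--Huber inequality states
that $\|f\nu-\nu\|\le1-\frac12e^{-H(f)}$. By convexity,
\[d_N(3t)\le1-\tfrac12c_te^{-C_t}.\]
Since $d_N$ is nonincreasing, (ii) follows.

(iii) The statistic $T=|\hat Z(1)|/\bar Z$ depends only on the configuration. Start from consecutive particles. Since $ak\to\infty$, Lemma
\ref{lem:initial} gives $|\hat Z_0(1)|=r\to1$. By \eqref{eq:meanvar}, Lemma \ref{lem:second} and Chebyshev's inequality, for small $t$,
\[
 \liminf_N\PP\big(T(\eta_t)\ge1-t^{1/8}\big)\ge1-Ct^{1/4}.
\]
On the other hand, $|\hat Z(1)|\le\bar Z-\min Z$, so that $T\le1-e^{-a\osc h}$. Lemma \ref{lem:stable} then gives
\[
 \nu\big(T\ge1-t^{1/8}\big)\le\nu\big(a\osc h\ge\tfrac18|\log t|\big)\le C/(\log t)^2 .
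\]
These two bounds prove (iii).

By (i) and (iii), $\tmix(\varepsilon)\asymp N^2$ for every $\varepsilon$. By (ii), $\limsup_N\tmix(1-\varepsilon)/N^2\to0$ as $\varepsilon\downarrow0$,
whereas $\tmix(\varepsilon)\ge\tmix(\frac12)\ge cN^2$ for $\varepsilon\le\frac12$. So there is no cutoff.
\end{proof}

\end{document}
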